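\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{\textbf{Quantum Cohomology of Moduli of Sheaves on del Pezzo Surfaces and Rational Curves on the Mirror}}
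\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We compute the Big Quantum Cohomology of the moduli spaces of stable sheaves of positive rank and primitive class on any del Pezzo surface $S$, in particular of $\Hilb^n(S)$ for every $n$. We give a presentation of the ring, obtain all genus zero invariants from one explicit series, and prove generic semisimplicity. The spectrum of the ring is a deformation of a scheme of rational curves on the surface mirror to $S$. This extends the computations of Graber \cite{gr} for $\Hilb^2(\PP^2)$ and of Pontoni \cite{po} for $\Hilb^2(\PP^1\times\PP^1)$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The Big Quantum Cohomology of a smooth projective variety records all its genus zero Gromov--Witten invariants. Hilbert schemes of points resist the usual methods of computing it, since they are not convex and their cohomology is rarely generated by divisors. Graber \cite{gr} treated $\Hilb^2(\PP^2)$. Pontoni \cite{po} presented the small ring of $\Hilb^2(\PP^1\times\PP^1)$ and reduced the big one to a family of invariants $\langle T_4^m\rangle_\beta$, which were left undetermined. For arbitrary $n$, the equivariant theories of $\C^2$ and of the $A_k$ resolutions are studied in \cite{op}, \cite{mo}. Nesterov related the invariants of moduli of sheaves on $S$ to sheaf counting on the product of $S$ and a curve \cite{ne}, and proved the crepant resolution conjecture for $\Hilb^n(S)$ in the contracted classes \cite{ne2}. We know of no published presentation of the big ring for general $n$ on a del Pezzo surface, nor in higher rank.

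Here we treat all del Pezzo surfaces and all positive ranks together. Let $M$ be the moduli space of stable sheaves of a primitive class $v$. An exceptional collection provides vectors $m_i\in\Z^2$ and integers $n_i$. Our main result (Theorem \ref{main}) identifies the spectrum of the Big Quantum Cohomology of $M$ with the scheme of pairwise coprime monic polynomials $P_i(x)$ of degrees $n_i$, modulo translation, such that
\[
\prod_j P_j(x)^{\det(m_i,m_j)}\equiv\pm z_i\,e^{g_i(x)}\pmod{P_i(x)} .
\]
The $z_i$ are Novikov variables, and the polynomials $g_i$ depend linearly on the deformation parameters. For $g_i=0$ the equations say that $\prod P_j^{m_j}$ maps the affine line to a log Calabi--Yau surface mirror to $S$. We also determine all genus zero invariants (Theorem \ref{alg}), including those left open in \cite{po}, and show that the ring is generically semisimple (Corollary \ref{ss}).

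The equations are the Bethe equations of a quiver gauge theory \cite{ns}, \cite{bpz}; for cotangent bundles of Grassmannians see \cite{psz}. Equalities between Euler characteristics of quiver moduli and virtual counts of rational curves go back to \cite{gp}, \cite{rsw}; for $\PP^2$ see \cite{ab}, \cite{ar}. Our theorem lifts such an equality to an isomorphism of rings. There are three difficulties: (1) $M$ is cut out of a quiver moduli space by a bundle which need not be convex, so quantum Lefschetz does not apply; (2) divisors do not generate $H^*(M)$; (3) clearing denominators creates spurious solutions, which must be shown not to contribute.

Section one describes $M$ by quivers. Section two computes the virtual classes we need and deals with (1). Section three contains the results on Quantum Cohomology, with $\Hilb^n(\PP^1\times\PP^1)$ written out. Section four interprets the solutions as curves and counts them, which settles (3). We use the wall-crossing theorem of \cite{zh} in slightly greater generality than it is stated there; Remark \ref{lci} explains why its proof applies.

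\section{The moduli space $M$}

In this section we realize $M$ both as a zero locus and as a critical locus.

\medskip\noindent
\textbf{Notations and conventions:} $S$ is a complex del Pezzo surface with canonical bundle $K$. Cohomology has complex coefficients and is graded by half the real degree. For $u\in K_0(S)$ put $\deg u=-K\cdot c_1(u)$ and $\mu(u)=\deg u/\rk u$. The \emph{charge} of $u$ is $m(u)=(\rk u,\deg u)$. By Riemann--Roch,
\[
\langle u,u'\rangle:=\chi(u,u')-\chi(u',u)=\det(m(u),m(u')).
\]
Fix a primitive class $v$ of rank $r>0$ and slope $\mu$. Fix a general $\xi\in\mathrm{Pic}(S)_{\mathbb Q}$ and put $\chi_\xi(u)=\chi(u)+\xi\cdot c_1(u)$. A torsion free sheaf is \emph{stable} if the pair $(\mu,\chi_\xi/\rk)$ is lexicographically smaller on every nonzero subsheaf of smaller rank. Let $M$ be the moduli space of stable sheaves of class $v$; we assume $\dim M>0$. Every Gieseker moduli space of class $v$ for $-K$ without strictly semistable sheaves arises in this way, with $\xi$ small. For $r=1$ we get $\Hilb^n(S)$.

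A module $X$ is $\theta$-\emph{semistable} if $\theta(X)=0$ and $\theta\ge0$ on its submodules.

\subsection{Helices}

A \emph{geometric helix} \cite{bs} is a sequence of vector bundles $(E_i)_{i\in\Z}$ with $E_{i+\ell}=E_i\otimes K^{-1}$, such that any $\ell$ consecutive terms form a full exceptional collection and $\Ext^{>0}(E_i,E_j)=0$ for $i<j$. The slopes $\mu_i=\mu(E_i)$ are nondecreasing, since $\langle E_i,E_j\rangle=\dim\Hom(E_i,E_j)$ for $0<j-i<\ell$. Exceptional bundles are slope stable, and exceptional objects have primitive charge \cite{ko}.

\begin{lemma}\label{helix}
There is a geometric helix with $\mu_0<\mu<\mu_1$.
\end{lemma}
\begin{proof}
It suffices to avoid the slope $\mu$. If $S$ is the blowup of $\PP^2$ in one or two points, take a geometric helix of line bundles \cite{hp}. Twisting shifts its slopes by any integer, and at most $\ell=12-K^2<K^2$ shifts modulo $K^2$ are forbidden. Every other $S$ has three-block collections \cite{kn}, and these generate geometric helices \cite{bs}. Their ranks solve a Markov type equation. Mutating the smallest term repeatedly makes all ranks exceed $r$. Since the charges are primitive, no slope then equals $\mu$.
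\end{proof}

Fix such a helix. The $k$-th \emph{thread} is $E=E_{k+1}\oplus\dots\oplus E_{k+\ell}$. Let $A=\mathrm{End}(E)$. The functor $\mathrm{RHom}(E,-)$ identifies the category of $A$-modules with a heart $\cA\subset D^b(S)$. The algebra $A$ has global dimension two, and
\[
B=\bigoplus_{j\geq0}\Hom(E,E\otimes K^{-j})
\]
is its $3$-preprojective algebra. Thus a $B$-module is an object $X\in\cA$ with a morphism $p:X\otimes K^{-1}\to X$. By \cite{ke}, Theorem 6.10, $B$ is a Jacobian algebra: one adds to the quiver of $A$ a reversed arrow $p_j$ for each minimal relation $\rho_j$, and takes the potential $\sum p_j\rho_j$. The algebra $B$ does not depend on $k$, and its quiver has no loops or $2$-cycles \cite{bs}. Each thread identifies dimension vectors with classes in $K_0(S)$. The form $\langle\ ,\ \rangle$ is the same for all threads, being the antisymmetrized adjacency matrix of this quiver.

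Put $\vartheta_\nu=\deg-\nu\rk$. A complex has \emph{type} $\nu$ if $H^{-1}$ is zero or torsion free and slope semistable of slope $\nu$, $H^0$ is zero-dimensional, and there is no other cohomology.

\begin{lemma}\label{tilt}
Let $\mu_k\le\nu<\mu_{k+1}$ and work in the $k$-th thread. Every $\vartheta_\nu$-semistable $B$-module $X$ has a submodule $X^+$ such that $X^-=X/X^+$ has type $\nu$, and $X^+$ is a direct sum of simple modules $E_i\otimes K[2]$ of slope $\nu$.
\end{lemma}
\begin{proof}
Let $\cH$ be the tilt of $\mathrm{Coh}(S)$ in which $H^{-1}$ has Harder--Narasimhan slopes $\le\nu$ and $H^0$ has slopes $>\nu$. The function $\vartheta_\nu$ is nonnegative on $\cH$ and vanishes exactly on objects of type $\nu$. Both $E$ and $E\otimes K[1]$ lie in $\cH$. By Serre duality, $\Hom(E,X[j])=0$ for $X\in\cH$ and $j\ne0,1$. Hence $\cA$ is a tilt of $\cH$: each $X\in\cA$ has a subobject $X^+\in\cA\cap\cH[1]$ with quotient $X^-\in\cA\cap\cH$.

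Tensoring by $K^{-1}$ raises slopes, so $\Hom(X^+\otimes K^{-1},X^-)=0$ and $X^+$ is a $B$-submodule. Semistability gives $\vartheta_\nu(X^\pm)=0$, so $X^+[-1]$ and $X^-$ have type $\nu$. Let $F=H^{-2}(X^+)$. The space $\Hom(E_i,X^+)$ is a quotient of $\Ext^2(E_i,F)=\Hom(F,E_i\otimes K)^*$, which vanishes unless $\mu(E_i\otimes K)=\nu$. Such $E_i$ have maximal slope in the thread and are mutually orthogonal. Their simple modules are the $E_i\otimes K[2]$, and a sum of these admits no nonzero $p$, by stability.
\end{proof}

\subsection{Two descriptions of $M$}

We now use the thread $E_1,\dots,E_\ell$. Let $S_i$ be its simple modules and $m_i=m(S_i)$. Write
\[
\n=-v=\sum n_i[S_i],\qquad n_i=-\chi(E_i,v).
\]
Let $V$ be the space of representations of dimension $\n$ of the acyclic quiver of $A$, and let $G=\prod GL(n_i)/\C^*$. The relations give an equivariant map $\rho:V\to R$ to a representation of $G$. The $B$-modules are the critical points of $\Psi=\langle p,\rho\rangle$ on $U=V\oplus R^*$. Define
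\[
\theta_0=\langle-,\n\rangle=r\vartheta_\mu,\qquad
\theta'=r\chi_\xi-\chi_\xi(v)\rk,\qquad
\theta=\theta_0+\epsilon\theta'\quad(0<\epsilon\ll1).
\]
Since $v$ is primitive and $\xi$ is general, $\theta(w)\neq0$ for $0<w<\n$. The quotients of the $\theta$-stable loci
\[
N=V^{st}/G\ \subset\ Y=U^{st}/G
\]
are therefore smooth, and $N$ is projective.

\begin{theorem}\label{descr}
The section $\rho$ is transversal on $N$, with zero locus $M$. The critical locus of $\Psi$ on $Y$ is also $M$.
\end{theorem}
\begin{proof}
If $F$ is slope semistable of slope $\mu$, then $\Hom(E,F)=\Ext^2(E,F)=0$, so $F[1]\in\cA$.

Let $X$ be a $\theta$-stable $B$-module of class $\n$. It is $\theta_0$-semistable, so it has type $\mu$ by Lemmas \ref{helix} and \ref{tilt}. Let $F=H^{-1}(X)$ and $T=H^0(X)$. Then $F[1]$ is a $B$-submodule, because $\Hom(F\otimes K^{-1}[1],T)=0$. Since $\theta$ is positive on points, $T=0$. Next, $p\in\Hom(F\otimes K^{-1},F)=0$. A saturated subsheaf $F'\subset F$ of slope $\mu$ gives a submodule $F'[1]$, so $F$ is stable.

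Conversely, let $F$ be stable. Submodules of $F[1]$ lie in $\cH$, so $F[1]$ is $\theta_0$-semistable. If $X'$ is a proper nonzero submodule with $\theta_0(X')=0$, then $X'$ and the quotient have type $\mu$. The cohomology sequence is
$0\to F'\to F\to F''\to T'\to0$, with $\rk F'<r$. Hence $\theta'(X')=\theta'(T')-\theta'(F')>0$.

The correspondence works in families. Finally, the cokernel of $d\rho$ is $\Ext^2(F,F)=0$.
\end{proof}

Let $V_i$ be the tautological bundles, with fibers $\Ext^1(E_i,F)$; they are defined up to a common twist. Their Chern roots $x_a$ are indexed by a set $\Xi$ with $n_i$ elements of \emph{type} $i$. A subset $C\subset\Xi$ has a class $[C]\in K_0(S)$ and a characteristic function $1_C$. Put
\[
\ft=\C^\Xi/\C(1,\dots,1),\qquad W=\prod\mathfrak S_{n_i},\qquad \cP=\C[\ft]^W=H^*(BG).
\]
We write $\delta$ for the product of the positive roots of $G$, and $e(R)$ for the product of the weights of $R$.

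\begin{rem}\label{gen}
Since $\Ext^2$ vanishes between any two points of $M$, the restriction $\cP\to H^*(M)$ is surjective \cite{kw}. So $\dim H^*(M)$ is the Euler characteristic $e(M)$. By Poincar\'e duality, $\iota_*:H^*(M)\to H^*(N)$ is injective, where $\iota$ is the inclusion.
\end{rem}

\section{Virtual Fundamental Classes}

In this section we compute the generating series of quasimaps from $\PP^1$ to $M$. We then show that its linear relations also hold for a toric series.

\subsection{Deformation theory of quasimaps}

A \emph{quasimap} \cite{ckm} is a map $u$ from a nodal curve to $[\rho^{-1}(0)/G]$ which lands in $M$ outside finitely many smooth points, its base points. Its class is $\beta=\sum\deg(u^*V_i)[S_i]\in K_0(S)/\Z\n$. We use the relative obstruction theory $R\pi_*u^*\mathbb T$, where
\begin{equation}\label{tangent}
\mathbb T=[\fg\to V\xrightarrow{d\rho}R]
\end{equation}
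sits in degrees $-1,0,1$. It is perfect because the cokernel of $u^*d\rho$ is supported at the base points.

Call a cocharacter $d\in\Z^\Xi/\Z$ \emph{effective} if $\theta$ is positive on every proper nonempty set $\{a:d_a\geq j\}$. The splitting type of a quasimap from $\PP^1$ is effective, since these sets give subrepresentations of its general fiber. So all genus zero classes lie in the monoid generated by the $w$ with $0<w<\n$ and $\theta(w)>0$. Let $\Lambda$ be the completion, degree by degree, of its monoid algebra, with $\deg z^\beta=\theta_0(\beta)\ge0$. Let $\KK$ be the fraction field of $\Lambda$. By Remark \ref{gen}, $\Lambda$ distinguishes the numerical classes of curves on $M$, and we use it as the Novikov ring.

Let $Q_{m|k}(\beta)$ be the space of stable genus zero quasimaps with $m\ge2$ heavy and $k$ light markings \cite{ck}. Heavy markings avoid the base points and carry classes of $H^*(M)$. Light markings may meet each other and the base points, and carry classes of $\cP$. Every component contains at least two nodes or heavy markings.

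Let $Q^\circ(\beta)$ be the space of quasimaps from a fixed $\PP^1$ with no base point at $\infty$. The group $\C^*$ acts, with weight $\hbar$ on $T_0\PP^1$. For $\tau\in\cP$ define by localization
\[
I(\tau)=\sum_\beta z^\beta\,ev_{\infty*}\big(ev_0^*\tau\cap[Q^\circ(\beta)]^{vir}\big).
\]
We extend $I$ linearly in $\hbar^{\pm1}$, $z$ and any further parameters. Since $I(1)$ has degree zero and $\deg z^\beta\geq0$, we have $I(1)=I_0+I_1/\hbar+O(\hbar^{-2})$ with $I_0\in\Lambda$.

\begin{theorem}[Zhou]\label{zhou}
Let $F^{Q}(\gamma)$ and $F^{GW}(\gamma)$, for $\gamma\in H^*(M)$, be the genus zero potentials of quasimaps without light markings and of stable maps. Up to terms of degree at most one in $\gamma$,
\[
F^{Q}(\gamma)=I_0^2\,F^{GW}\big((\gamma+I_1)/I_0\big).
\]
\end{theorem}
\begin{proof}
By the main theorem of \cite{zh}, $F^Q(\gamma)$ is the descendant potential evaluated at $\gamma+I_1-(I_0-1)\psi$, up to such terms. Apply the dilaton equation.
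\end{proof}

\begin{rem}\label{lci}
In \cite{ckm}, \cite{ck} and \cite{zh} the affine scheme $\rho^{-1}(0)$ is assumed to be a local complete intersection. Ours need not be one at unstable points. The assumption plays no part in constructing the moduli spaces, including Zhou's master space, or in proving them proper: they are closed in the corresponding spaces for $V$. It serves to make $R\pi_*u^*\mathbb T$ a perfect relative obstruction theory. The localization and node-splitting arguments use only this form of the theory and the equality $\mathbb T|_M=T_M$. They therefore apply unchanged to the complex (\ref{tangent}). The same extension is used for stacks of sheaves in \cite{ne}.
\end{rem}

\subsection{The series $I(\tau)$}

For a weight $w$ and a cocharacter $d$ put
\[
[w]_d=\frac{\prod_{k\le w(d)}(w+k\hbar)}{\prod_{k\le0}(w+k\hbar)}.
\]
With $\alpha$ running over the roots of $G$, define
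\begin{equation}\label{series}
\hat I(\tau)=\sum_{d\ \mathrm{effective}}z^d\,\tau(x+\hbar d)\,
\frac{\prod_\alpha[\alpha]_d\ \prod_{w\in R}w[w]_d}{\prod_{w\in V}[w]_d}.
\end{equation}
After expansion in $1/\hbar$ its coefficients lie in $\cP$, since the poles along the roots cancel in each $W$-orbit.

\begin{proposition}\label{formula}
In $H^*(N)$ we have $\hat I(\tau)=\iota_*I(\tau)$. In $H^*(Y)$ the coefficients of $\hat I(\tau)$ are supported on $\Psi^{-1}(0)$.
\end{proposition}
\begin{proof}
Let $G_d$ be the parabolic subgroup of $d$. Let $\fg_d,V_d,R_d$ be the sums of the weight spaces with $w(d)\geq0$. The fixed loci in $Q^\circ$ are indexed by $W$-orbits of cocharacters (compare \cite{we}). They are
\[
M_d=\big(V_d^{st}\cap\rho^{-1}(0)\big)/G_d .
\]
A weight $w$ gives a line bundle of degree $w(d)$ on $\PP^1$. Its $H^0$ has weights $w+k\hbar$ with $0\le k\le w(d)$, and its $H^1$ has those with $w(d)<k<0$. The fixed part of the obstruction theory is thus $[\fg_d\to V_d\to R_d]$, and $[M_d]^{vir}$ pushes forward to $e(R_d)$ on $V_d^{st}/G_d$. The inverse Euler class $c_d$ of the moving part is the fraction in (\ref{series}) with the factors free of $\hbar$ omitted. The omitted factors are
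\[
e(R_d)\,e(V/V_d)/e(\fg/\fg_d).
\]
Pushing forward along $G\times_{G_d}V_d\to V$ multiplies by $e(V/V_d)/e(\fg/\fg_d)$ and sums over the orbit of $d$. This proves the first claim.

Let $U_d=V_d\oplus R_d^\perp$. Then $e(U/U_d)=\pm e(V/V_d)e(R_d)$. So the same sum is the pushforward of $\pm\tau(x+\hbar d)c_d$ along $G\times_{G_d}U_d\to U$. Since $\rho(V_d)\subset R_d$, the function $\Psi$ vanishes on $U_d$.
\end{proof}

\subsection{Some vanishing results}

The next lemma replaces convexity. It is in the spirit of the $p$-fields of \cite{cl} and of narrow quantum Serre duality \cite{sh}.

\begin{lemma}\label{narrow}
A class in $H^*(Y)$ which is supported on $\Psi^{-1}(0)$ and vanishes on $N$ is zero.
\end{lemma}
\begin{proof}
Let $Y_+=\{\mathrm{Re}\,\Psi>0\}$. The class lifts to $H^*(Y,Y_+)$. A Hermitian metric on the bundle $R$ over $N$ gives a smooth map $j:N\to Y$, defined by $p=\bar\rho$. It is homotopic to the inclusion, and $\Psi\circ j=|\rho|^2$. We claim that
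\[
j^*:H^*(Y,Y_+)\to H^*(N,N-M)
\]
is an isomorphism.

The left side is the cohomology of $\mathcal F=R\Gamma_{Y-Y_+}\C_Y$. The variety $Y$ is projective over the cone $\mathrm{Spec}\,\C[U]^G$. Scaling $p$ contracts this cone to its vertex, because the quiver of $A$ is acyclic. Positive real scalings preserve $\mathcal F$, so its cohomology can be computed on the fiber over the vertex. There $\mathcal F$ is the complex of vanishing cycles of $\Psi$, which is supported on $M$ by Theorem \ref{descr}. Near $M$ the components $\rho_k,p_k$ are part of a coordinate system, and $\{\mathrm{Re}\sum p_k\rho_k>0\}$ retracts onto $\{p=\bar\rho\neq0\}$. So $j^*$ is an isomorphism on stalks, which proves the claim.

Under the Thom isomorphism, $H^*(N,N-M)\to H^*(N)$ is $\iota_*$, which is injective. Hence the lift vanishes.
\end{proof}

Let $J\subset\C[\ft]$ be the ideal generated by the products $\prod_{u(1_C)=1}u$, where $u$ runs over the weights of $U$, and $C\subset\Xi$ satisfies $\theta([C])>0$. For $\varphi\in\C[\ft]$ define a series with coefficients in $\C[\ft]/J$:
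\[
I^T(\varphi)=\sum_d\varepsilon(d)z^d\,\frac{\varphi(x+\hbar d)}{\prod_{u\in U}[u]_d},
\qquad
\varepsilon(d)=(-1)^{\sum_{\alpha>0}\alpha(d)+\sum_{w\in R}w(d)}.
\]
Only effective $d$ contribute. Indeed, if $\theta<0$ on $\{d_a\ge j\}$, the term is divisible by the generator of $J$ attached to the complementary set.

\begin{theorem}\label{vanish}
If $I(\tau)=0$, then $I^T(\delta\,e(R)\,\tau)=0$.
\end{theorem}
\begin{proof}
By Proposition \ref{formula} and Lemma \ref{narrow}, $\hat I(\tau)$ vanishes in $H^*(Y)$. The kernel of $\cP\to H^*(Y)$ is spanned by pushforwards from the spaces of representations with a chosen destabilizing subrepresentation \cite{fr}. Such a pushforward, multiplied by $\delta$, is a sum of $W$-translates of multiples of a generator of $J$. Hence $\delta\hat I(\tau)\equiv0$ modulo $J$. The identities
\[
[\alpha]_d[-\alpha]_d=(-1)^{\alpha(d)}\frac{\alpha+\alpha(d)\hbar}{\alpha},
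\qquad
w[w]_d=(-1)^{w(d)}\frac{w+w(d)\hbar}{[-w]_d}
\]
show that $\delta\hat I(\tau)=I^T(\delta\,e(R)\,\tau)$.
\end{proof}

\section{Quantum Cohomology}

In this section we determine the genus zero invariants of $M$ and give a presentation of its Quantum Cohomology.

\medskip\noindent
\textbf{Notations:} let $\sigma_j$ be a homogeneous basis of the part of $\cP$ of degree at most $\max(n_1,\dots,n_\ell,\dim M)$. The $\sigma_j$ generate $\cP$ and span $H^*(M)$. Put $s=\sum s_j\sigma_j$, with formal variables $s_j$, and $\cP_s=(\cP\otimes\Lambda)[[s_j]]$. We adjoin $\hbar$ before completing in the $s_j$. Since $\deg z^\beta\ge0$, each order in the $s_j$ involves bounded degrees in $x$ and $\hbar$. Successive approximation modulo $(z,s_j)$ therefore converges in these rings.

\subsection{The Big Quantum Cohomology Ring}

Let $*_\gamma$ be the big quantum product at $\gamma$. Let $\Omega^{GW}(\gamma)$ be the Hessian of $F^{GW}$, viewed as an endomorphism of $H^*(M)$. Then $\partial_c\Omega^{GW}=c\,*_\gamma$, and $\Omega^{GW}(\gamma)1=\gamma$. The next two statements adapt constructions of \cite{ck} and \cite{psz}.

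\begin{proposition}\label{kappa}
There are a series $\Phi\in H^*(M)\otimes\Lambda[[s_j]]$ and a surjective algebra homomorphism
\[
\kappa:\cP_s\to\big(H^*(M)\otimes\Lambda[[s_j]],*_\Phi\big)
\]
such that $\Phi\equiv s|_M$ and $\kappa(\tau)\equiv\tau|_M$ modulo $z$. Moreover $\kappa(\sigma_j)=\partial\Phi/\partial s_j$ and $\Phi|_{s=0}=I_1/I_0$.
\end{proposition}
\begin{proof}
Using the spaces $Q_{2+m|k}(\beta)$, define an endomorphism $\Omega(\gamma,s)$ by
\[
\int_M(\Omega a)\,b=\sum\frac{z^\beta}{m!\,k!}\langle a,b,\gamma^m\,|\,s^k\rangle_\beta .
\]
Let $\Omega_\tau$ be the same series with one more light insertion $\tau$.

Take two extra markings, heavy or light. With the first two markings they define a cross ratio. Comparing its two boundary values which separate $a$ from $b$ shows that all the operators $\partial_c\Omega$ and $\Omega_\tau$ commute. Since $(\partial_c\Omega)1\equiv c$ modulo $z$, the vector $1$ is cyclic for the $\partial_c\Omega$. Hence $\Omega_{\sigma_j}=\partial_{c_j}\Omega$ for a unique series $c_j$. The vector fields $\partial/\partial s_j-\partial_{c_j}$ annihilate $\Omega$, and so they annihilate $\Omega^{GW}(\Omega1)$. These two series agree at $s=0$ by Theorem \ref{zhou}. By induction on the order in $s$, they are equal.

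Now set $\gamma=0$, $\Phi=\Omega1$ and $\kappa(\tau)=\Omega_\tau1$. The operators $\partial_c\Omega$ are the multiplications for $*_\Phi$, so $\Omega_\tau=\kappa(\tau)\,*_\Phi$. For $\gamma=0$ the domain curves are chains. The third boundary value of the cross ratio is then attained exactly where the two light markings coincide. This gives $\Omega_\sigma\Omega_\tau=\Omega_{\sigma\tau}$. The congruences come from the terms with $\beta=0$, and they imply surjectivity.
\end{proof}

\begin{lemma}\label{birk}
There is an invertible operator $L=1-\Omega^{GW}(\Phi)/\hbar+O(\hbar^{-2})$ such that, for $\tau$ polynomial in $\hbar$, the series $Z(\tau)=L\,I(\tau e^{s/\hbar})$ is polynomial in $\hbar$. Every cohomology valued series polynomial in $\hbar$ is of the form $Z(\tau)$. Modulo $\hbar$,
\[
Z(\tau)\equiv\kappa(\tau)*_\Phi Z(1).
\]
\end{lemma}
\begin{proof}
Consider quasimaps from a parametrized $\PP^1$ with $k$ light markings and one heavy marking over $\infty$. Chains of bubbles are allowed over $\infty$, and the moduli space is proper. Insert $\tau$ at $0$ and $s$ at the light markings, push forward equivariantly by the heavy marking, and sum with weights $z^\beta/k!$. The result $Z(\tau)$ is polynomial in $\hbar$. It is congruent to $\tau|_M$ modulo $(z,s_j)$, so $Z$ is surjective.

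Apply localization. The base point and the light markings at $0$ contribute $I(\tau e^{s/\hbar})$. The chain at $\infty$ contributes the operator $L$ given by
\[
\int_M(La)\,b=\int_Mab+\sum\frac{z^\beta}{k!}\Big\langle\frac{a}{-\hbar-\psi},b\,\Big|\,s^k\Big\rangle_\beta .
\]
For $\hbar=0$ we may move the point carrying $\tau$ from $0$ to $\infty$. It then lies on a bubble, and splitting the node gives $Z(\tau)=\Omega_\tau Z(1)$.
\end{proof}

\subsection{An algorithm for the genus zero invariants}

\begin{theorem}\label{alg}
For each $a\in H^*(M)$ one can find, order by order in $z$ and $s$, a series $\tau_a$ polynomial in $\hbar$ such that $\hat I(\tau_ae^{s/\hbar})=\iota_*a+O(1/\hbar)$ in $H^*(N)$. For any such choice,
\[
\hat I(\tau_ae^{s/\hbar})=\iota_*\big(a+\hbar^{-1}\Omega^{GW}(\Phi)a\big)+O(\hbar^{-2}).
\]
In particular the series \emph{(\ref{series})} determines all genus zero invariants of $M$.
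\end{theorem}
\begin{proof}
The part of $I(\tau e^{s/\hbar})$ which is polynomial in $\hbar$ is congruent to $\tau|_M$ modulo $(z,s_j)$. So $\tau_a$ is found by successive corrections. By Lemma \ref{birk}, $Z(\tau_a)=a$, and hence $I(\tau_ae^{s/\hbar})=L^{-1}a$. This is the formula. Since $\iota_*$ is injective, we obtain $\Omega^{GW}(\Phi)$, and the case $a=1$ gives $\Phi$. Restrict $s$ to a subspace mapping isomorphically to $H^*(M)$ and invert $\Phi$. This yields all invariants with at least two insertions, and the divisor equation gives the others.
\end{proof}

\subsection{A presentation of the ring}

Let $\ft^\circ\subset\ft$ be the open set where $x_a\ne x_b$ for all $a,b$ of different types. Then $\ft^\circ/W$ parametrizes pairwise coprime monic polynomials $P_i(x)=\prod(x-x_a)$ of degrees $n_i$, modulo translation. For $a$ of type $i$ put $m_a=m_i$ and
\[
h_a=\prod_jP_j(x_a)^{\det(m_i,m_j)},\qquad
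\zeta_i=(-1)^{\chi(S_i,v)+1}z_i,\qquad z_i=z^{[S_i]}\in\KK .
\]
Indices with $n_i=0$ play no role. The product of all the $h_a$ is the constant $(-1)^{\chi(v,v)+\sum n_i}=\prod\zeta_i^{n_i}$. By symmetry $\partial s/\partial x_a=g_i(x_a)$, for a polynomial $g_i$ with $W$-invariant coefficients.

\begin{definition}
The scheme $\tilde{\cC}_s\subset\ft^\circ$ over $\KK[[s_j]]$ is defined, order by order in $s$, by the equations $h_a=\zeta_i\exp(\partial s/\partial x_a)$. The scheme $\cC_s\subset\ft^\circ/W$ is defined by
\begin{equation}\label{bethe}
\prod_jP_j^{\det(m_i,m_j)}\equiv\zeta_i\,e^{g_i}\pmod{P_i},\qquad i=1,\dots,\ell .
\end{equation}
For $s=0$ we write $\tilde{\cC}$ and $\cC$.
\end{definition}

\begin{lemma}\label{sign}
Multiplication by $\delta$ identifies $\mathcal O(\cC_s)$ with the anti-invariant part of $\mathcal O(\tilde{\cC}_s)$.
\end{lemma}
\begin{proof}
Write the difference of the two sides of (\ref{bethe}) as $\sum_{k<n_i}c_{ik}x^k$ modulo $P_i$. The invariant functions $c_{ik}$ generate the ideal of $\cC_s$. The sums $\sum_kc_{ik}x_a^k$ generate the ideal of $\tilde{\cC}_s$. So the second ideal is contained in $(c_{ik})$, and it contains every $\delta c_{ik}$ by Cramer's rule. The lemma follows, since the anti-invariant functions are $\delta$ times the invariant ones.
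\end{proof}

\begin{theorem}\label{main}
The kernel of $\kappa$ consists of the elements of $\cP_s$ which vanish on $\cC_s$, and $\kappa$ induces an isomorphism
\[
\big(H^*(M)\otimes\KK[[s_j]],*_\Phi\big)\ \cong\ \mathcal O(\cC_s).
\]
\end{theorem}
\begin{proof}
Suppose $\kappa(\tau)=0$. By Lemma \ref{birk}, $Z(\tau)=\hbar Z(\tau')$ for some $\tau'$. Then $I((\tau-\hbar\tau')e^{s/\hbar})=0$. By Theorem \ref{vanish},
\[
I^T(\varphi\,e^{s/\hbar})=0,\qquad\text{where }\varphi=\delta\,e(R)(\tau-\hbar\tau').
\]
We now use the relations of toric quantum cohomology. For $d=1_C$ with $\theta([C])>0$ put
\[
\square_C\psi=\psi(x)\prod_{u(d)=1}u-\varepsilon(d)z^d\,e^{(s(x+\hbar d)-s(x))/\hbar}\,\psi(x+\hbar d)\prod_{u(d)=-1}u .
\]
Shifting the summation index by $d$ gives $I^T(e^{s/\hbar}\square_C\psi)=0$. Choose a homogeneous basis $\varphi_k$ of a complement of $J$. Modulo $z$, the elements $\square_C\psi$ span $J$. By successive approximation we can write
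\[
\varphi=\sum c_k\varphi_k+\sum\square_C\psi_C,
\]
with scalars $c_k$, and with everything polynomial in $\hbar$. The series $I^T(\varphi_ke^{s/\hbar})$ are congruent to $\varphi_k$ modulo $(z,s_j)$, hence independent. So all $c_k$ vanish.

Set $\hbar=0$. Then $\square_C\psi$ vanishes wherever
\[
\prod_{u\in U}u^{u(d)}=\varepsilon(d)z^de^{\partial_ds}.
\]
Both sides are multiplicative in $d$. Take $d=1_{\{a\}}$, with $a$ of type $i$. The quiver of $B$ has $\dim\Ext^1(S_i,S_j)+\dim\Ext^2(S_j,S_i)$ arrows from $i$ to $j$. So the left side is $\pm h_a$, and this sign combines with $\varepsilon(d)$ to give $(-1)^{\chi(S_i,v)+1}$. These are the equations of $\tilde{\cC}_s$. Thus $\delta\,e(R)\,\tau$ vanishes on $\tilde{\cC}_s$. Since $e(R)$ is invertible on $\ft^\circ$, Lemma \ref{sign} shows that $\tau$ vanishes on $\cC_s$.

We obtain an algebra homomorphism $H^*(M)\otimes\KK[[s_j]]\to\mathcal O(\cC_s)$. By Theorem \ref{count}, whose proof does not use the present theorem, $\tilde{\cC}$ is finite and $\cC$ has length $e(M)$. So $\cC$ is closed in $\ft/W$, and the homomorphism is surjective. The scheme $\tilde{\cC}_s$ is cut out by $\dim\ft$ equations, so it is flat over $\KK[[s_j]]$. By Lemma \ref{sign}, $\mathcal O(\cC_s)$ is free of rank $e(M)$. A surjection between free modules of equal rank is an isomorphism. The description of the kernel follows, since the target of $\kappa$ embeds in $H^*(M)\otimes\KK[[s_j]]$.
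\end{proof}

\begin{corollary}\label{ss}
The Big Quantum Cohomology of $M$ is generically semisimple. Hence \emph{(\ref{series})} determines the Gromov--Witten invariants of $M$ in all genera.
\end{corollary}
\begin{proof}
We show that the spectrum is reduced, as in the criterion of \cite{hmt}. The power sums $\frac1k\sum x_a^k$ over the roots of $P_i$, for $1\le k\le n_i$, are coordinates on $\C^\Xi/W$. The partial derivatives of $s$ in these coordinates are the coefficients of $g_i$ modulo $P_i$. Divide (\ref{bethe}) by $\zeta_i$ and take logarithms. The equations become $ds=\eta$, where $\eta=\sum_a\log(h_a/\zeta_i)\,dx_a$ is a one-form on the formal neighbourhood of $\cC$ in $\ft/W$, independent of $s$. The $d\sigma_j$ span each cotangent space, so the equations can be solved for some of the $s_j$. Hence $\mathcal O(\cC_s)$ is regular, and its generic fiber is reduced. The last assertion follows from Teleman's reconstruction theorem \cite{te}.
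\end{proof}

\subsection{The Small Quantum Cohomology Ring}

At $s=0$, Theorem \ref{main} identifies $\mathcal O(\cC)$ with the small ring for the Novikov variables $q^\beta=z^\beta\exp\int_\beta I_1/I_0$. This change of variables is often trivial. Let $y=z^{[\mathcal O_{pt}]}$.

\begin{proposition}\label{mirror}
Suppose that $r$ and $\deg v$ are coprime. Then $I_0=1$. The divisor part of $I_1$ is zero for $r\geq2$, and is $\log(1+y)\,c_1(M)$ for $r=1$. At $s=0$, a linear $\sigma\in\cP$ satisfies $\kappa(\sigma)=\sigma|_M+\partial_\sigma I_1$, where $\partial_\sigma z^\beta=\sigma(\beta)z^\beta$.
\end{proposition}
\begin{proof}
The first two claims concern the $d\neq0$ with $\theta_0(d)=0$. A point of $M_d$ is a filtration of some $F[1]$ whose graded pieces have type $\mu$. By coprimality only one piece has nonzero rank. It is the last one, since $F[1]$ has no zero-dimensional quotient. If the other pieces have total length $l$, then $M_d$ has virtual dimension $\dim M-rl$. By homogeneity it contributes $O(\hbar^{-rl})$.

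If $r=l=1$, then $z^d=y^k$ for some $k\ge1$, and $M_d$ is the nested Hilbert scheme $S^{[n-1,n]}$, which is smooth of dimension $2n$. Its obstruction bundle has rank one and surjects onto $\Ext^2(\mathcal O_{pt},\mathcal O_{pt})=K^{-1}|_{pt}$. So $[M_d]^{vir}$ pushes forward to $c_1(M)$. The complex $\mathbb T$ has virtual rank one in each of the weights $\pm k$. The leading term of $c_d$ is therefore $(-1)^{k-1}/(k\hbar)$, and the sum over $k$ is the logarithm. (The same term appears in \cite{ne}.)

Finally, $I(\sigma)=(\sigma+\hbar\partial_\sigma)I(1)$. Lemma \ref{birk} gives $Z(1)=1$ and $Z(\sigma)=\sigma|_M+\partial_\sigma I_1$.
\end{proof}

Let $M=\Hilb^n(\PP^1\times\PP^1)$, with $n\ge2$. Let $H_1,H_2$ be the divisors induced by $\mathcal O(1,0)$ and $\mathcal O(0,1)$, and let $D=c_1(\mathcal O^{[n]})$. Let $q_1,q_2,-t$ be the Novikov variables dual to $H_1,H_2,D$.

\begin{theorem}\label{quadric}
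Over $\KK$, the Small Quantum Cohomology of $\Hilb^n(\PP^1\times\PP^1)$ is the ring of functions on the scheme of pairwise coprime monic polynomials $P_1,\dots,P_4$ of degrees $n,n,n+1,n$, modulo translation, such that
\begin{align*}
P_1&\ \big|\ (1-t)^2P_2^2P_3^2-q_2t^{n+1}P_4^4, &
P_2&\ \big|\ q_2t^{n-1}P_4^2-q_1P_1^2,\\
P_4&\ \big|\ (1-t)^2t^{n-1}P_2^2P_3^2-q_1P_1^4, &
P_3&\ \big|\ t^nP_4^2-P_1^2 .
\end{align*}
If $\pi_i$ is the sum of the roots of $P_i$, then $H_1=\pi_2-\pi_4$, $H_2=\pi_1-\pi_2$, and
\[
D=\pi_1+H_1-n(\pi_2+\pi_3-\pi_1-\pi_4)+\frac{2t}{1-t}(H_1+H_2).
\]
\end{theorem}
\begin{proof}
Take the thread $\mathcal O(1,0),\mathcal O(1,1),\mathcal O(2,0),\mathcal O(2,1)$. Its simple modules are $\mathcal O(1,0)$, $\mathcal O(1,-1)[1]$, $\mathcal O[1]$, $\mathcal O(0,-1)[2]$. Their charges are $(1,2)$, $(-1,0)$, $(-1,0)$, $(1,-2)$. For $E_i=\mathcal O(a,b)$ we have $c_1(V_i)=D-aH_1-bH_2$. Proposition \ref{mirror} then gives $y=-t$ and
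\[
\zeta_1=\frac{q_2t^{n+1}}{(1-t)^2},\qquad
\zeta_2=\frac{q_1}{q_2t^{n-1}},\qquad
\zeta_3=t^{-n},\qquad
\zeta_4=\frac{(1-t)^2t^{n-1}}{q_1}.
\]
Substitute in (\ref{bethe}). As $\theta_0$ is even, $I_1$ has no scalar part, and Proposition \ref{mirror} gives the formulas for the divisors.
\end{proof}

\begin{rem}
For $n=2$ put $b^2=q_1(1+t)^2/(1-t)^2$ and $\lambda^2=q_2t(1+t)^2/(1-t)^2$. Then
\[
P_1=x^2-(1-t^{-1})\lambda x-b^2,\qquad P_2=x^2-b^2,\qquad P_4=x^2-b^2/t
\]
and $P_3=(x+\lambda/t)(P_1+tP_4)/(1+t)$ form a solution. In the notation of \cite{po}, $T_i=H_i$ for $i=1,2$, $T_3=H_1+H_2+D$ and $q_3=-t$. This solution has $T_1=0$ and $(1-q_3)T_3=-2q_3T_2$, in agreement with the fourth relation in \S3.3 of \cite{po}.
\end{rem}

\section{Enumerative applications}

We now interpret $\cC$ as a scheme of rational curves and compute its length. Here the $\zeta_i$ may be nonzero elements of any field containing $\C$, with $\prod\zeta_i^{n_i}=\prod h_a$. We assume that $\zeta$ is \emph{nonresonant}: $\zeta^u\ne\pm1$ for every nonzero class $u$ of charge zero. This holds for the $\zeta_i\in\KK$ used above, since $z^u$ is constant only for $u\in\Z\n$.

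\subsection{The basic correspondence}

Take a smooth projective toric surface whose fan contains the rays of the $m_i$ and of $-m(\n)$. The character $\det(m_i,-)$ is a coordinate on the boundary divisor of $m_i$. For each $i$, blow up the point where this coordinate equals $\zeta_i$, and then remove the strict transform of the boundary. The resulting log Calabi--Yau surface $\check S_\zeta$ is the union of the torus and of disjoint affine lines $\Gamma_i$. These surfaces are the mirrors attached to the exceptional collection, with the $m_i$ as vanishing cycles (compare \cite{ako}).

\begin{proposition}\label{curves}
A morphism $\mathbb A^1\to\check S_\zeta$ which meets the torus and has intersection $n_i$ with each $\Gamma_i$ is of the form $c\prod P_i^{m_i}$, with $c$ in the torus. The scheme $\cC$ parametrizes those with $c=1$, modulo translation. If $r$ and $\deg v$ are coprime, it parametrizes all of them, modulo $\mathrm{Aut}(\mathbb A^1)$.
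\end{proposition}
\begin{proof}
Let $P_i$ define the preimage of $\Gamma_i$. Comparing divisors of characters gives the stated form. Near $\Gamma_i$, coordinates are given by a character $\omega$ with $\omega(m_i)=1$, and by $(\omega_i-\zeta_i)/\omega$, where $\omega_i=\det(m_i,-)$. So the map extends over the roots of $P_i$ exactly when $\omega_i\equiv\zeta_i$ modulo $P_i$. For $c=1$ this is (\ref{bethe}).

Multiplying the conditions over all roots shows that $c$ is killed by the character $\det(m(\n),-)$. If $m(\n)$ is primitive, then $c=\lambda^{m(\n)}$ for a unique $\lambda$, and a unique rescaling of $x$ makes $c=1$.
\end{proof}

\subsection{Enumerative results}

\begin{theorem}\label{count}
For nonresonant $\zeta$, the scheme $\tilde{\cC}$ is finite and $\cC$ has length $e(M)$.
\end{theorem}

\begin{corollary}
The spectrum of the Small Quantum Cohomology of $\Hilb^n(S)$ over $\KK$ is the scheme of curves on $\check S_\zeta$ described in Proposition \ref{curves}. For every nonresonant $\zeta$, the number of these curves, with multiplicity, is the coefficient of $q^n$ in $\prod_{k\ge1}(1-q^k)^{-e(S)}$.
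\end{corollary}
\begin{proof}
Combine Theorems \ref{main} and \ref{count} with G\"ottsche's formula \cite{go}.
\end{proof}

\begin{rem}
For $\PP^1\times\PP^1$ the Newton polygon of the curves has area $2n^2+2n$. After the blowups their self-intersection is $4n^2+4n-\sum n_i^2=2n-1$, and they meet the anticanonical boundary once. So they have arithmetic genus $n$. Thus a count of Yau--Zaslow type, as in \cite{bl}, agrees with the Euler characteristic of a Hilbert scheme because the two numbers are the dimensions of one ring.
\end{rem}

\subsection{Proof of Theorem \ref{count}}

Let $\mathsf T\subset(\C^*)^\Xi$ be the hypersurface where the product of the coordinates equals $\prod h_a$. The map $h=(h_a):\ft^\circ\to\mathsf T$ is $W$-equivariant, and $\tilde{\cC}=h^{-1}(\zeta)$.

\begin{lemma}\label{proper}
The map $h$ is finite and flat over a $W$-invariant open set $\mathsf T^\circ$ containing all nonresonant $\zeta$.
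\end{lemma}
\begin{proof}
Remove from $\mathsf T$ the hypersurfaces $\prod h_a^{d_a}=\pm1$, where $d$ has nonzero class and zero charge. Only finitely many $d$ will be needed. The map is affine, between smooth varieties of equal dimension, so it suffices to prove properness.

Let the $x_a$ be distinct elements of a discretely valued field, such that $h(x)$ specializes into $\mathsf T^\circ$. A \emph{cluster} is the set of indices of the $x_a$ in some disc. A cluster $C$ with at least two elements has a depth $\nu_C=\min_{a,b\in C}\mathrm{val}(x_a-x_b)$. It is partitioned by its \emph{children}, the maximal proper subclusters. For any $a\in C$ put
\[
\omega(C)=\sum_{b\in\Xi}\min\big(\mathrm{val}(x_a-x_b),\nu_C\big)\,m_b\in\mathbb R^2 .
\]
Then $\omega(\Xi)=\nu_\Xi m(\n)$. A child $C'$ with at least two elements has
\begin{equation}\label{edge}
\omega(C')=\omega(C)+(\nu_{C'}-\nu_C)\,m([C']).
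\end{equation}
Write $\approx$ for equality up to sign and up to a unit with residue $1$. For any child $C'$ and any $a\in C'$,
\begin{equation}\label{prod}
h_{C'}:=\prod_{a'\in C'}h_{a'}\approx\prod_{b\notin C'}(x_a-x_b)^{\det(m([C']),m_b)} .
\end{equation}
If $m([C'])=0$, then $h_{C'}\approx1$, which is excluded. Taking valuations in (\ref{prod}) gives $\det(m([C']),\omega(C))=0$.

Suppose $\omega(C)\neq0$. Then the children of $C$ have charges $k'm,k''m,\dots$ for a single primitive $m$. In (\ref{prod}) the factors coming from each other child cancel. So $h_{C'}\approx\gamma^{k'}$, with $\gamma$ independent of the child. Hence $h_{C'}^{k''}h_{C''}^{-k'}\approx1$, which forces $k''[C']=k'[C'']$. Thus \emph{the classes of all children are positive multiples of $[C]$}.

This is impossible for $C=\Xi$, as $\n$ is primitive. So $\omega(\Xi)=0$ and $\nu_\Xi=0$. Let $C$ be a child of $\Xi$ with at least two elements. By (\ref{edge}), $\omega(C)$ is a positive multiple of $m([C])\ne0$. By induction the same holds for its subclusters, and all their classes are proportional to $[C]$, down to the single elements. So all elements of $C$ have one type. Therefore $\mathrm{val}(x_a-x_b)\ge0$ always, with equality for different types. This says that $x$ specializes into $\ft^\circ$.
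\end{proof}

Fix a general linear function $\theta_+$ which is positive on all the $S_i$. For $y\in\mathbb R^2$ put $\theta_y=\theta_++\det(m(-),y)$. For a dimension vector $w\ne0$, the set $\{y:\theta_y(w)=0\}$ is a line parallel to $m(w)$, or is empty if $m(w)=0$. The next lemma is a form of the attractor conjecture of \cite{bmp}, which was proved for $\PP^2$ in \cite{bdlp}.

\begin{lemma}\label{incoming}
Let $X$ be a $\theta_y$-semistable $B$-module of class $w$, with $y$ sufficiently far along this line in the direction $-m(w)$. Then $w$ is a multiple of some $[S_i]$.
\end{lemma}
\begin{proof}
In the limit, $X$ is semistable for $-\langle-,w\rangle$. Index the vertices periodically. In the $k$-th thread, the simple modules at the vertices $k$ and $k+1$ are $E_k[2]$ and $E_{k+1}$. The charges in different threads differ by linear maps of determinant one. So either $m_k=m_{k+1}$ or $\det(m_k,m_{k+1})>0$, and the second case does occur. By periodicity, the half-open sectors from $m_k$ to $m_{k+1}$ cover the punctured plane.

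Choose $k$ whose sector contains $m(w)$, and work in that thread. Then $w$ has positive rank and a slope $\nu\in[\mu_k,\mu_{k+1})$, and $X$ is $\vartheta_\nu$-semistable. Apply Lemma \ref{tilt}. On classes with $\vartheta_\nu=0$ we have $\theta_y=\theta_++c\rk$ for a constant $c$. Since $\theta_y(w)=0$, we get $c<0$. Now $\rk X^-\le0$, so a nonzero quotient $X^-$ would have $\theta_y(X^-)>0$, against semistability. Hence $X=X^+$ is a sum of simple modules of equal charge, all killed by $\theta_y$. As $\theta_+$ is general, only one vertex occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
\textbf{STEP 1.} By Lemma \ref{proper}, $\tilde{\cC}$ is finite and $h_*\mathcal O$ is a $W$-equivariant vector bundle on $\mathsf T^\circ$. Let $\sigma\in W$. Its cycle lengths have no common factor, as $\n$ is primitive, so $\mathsf T^\sigma$ is irreducible. The trace of $\sigma$ on $\mathcal O(\tilde{\cC})$ can therefore be computed on the fiber over a general point of $\mathsf T^\sigma$.

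Only the fixed points of that fiber contribute, and at these $h^\sigma:(\ft^\circ)^\sigma\to\mathsf T^\sigma$ is \'etale. By the coherent Lefschetz formula \cite{bfq}, each contributes the ratio of the determinants of $1-\sigma$ on the conormal spaces of $\mathsf T^\sigma$ and $\ft^\sigma$. These representations are isomorphic, so the ratio is $1$. Lemma \ref{sign} gives
\begin{equation}\label{length}
\mathrm{length}\,\cC=\frac1{|W|}\sum_\sigma\mathrm{sgn}(\sigma)\deg h^\sigma
=\sum_\lambda\frac{\deg h^\lambda}{|\mathrm{Aut}\,\lambda|}\prod_{k\in\lambda}\frac{(-1)^{k-1}}{k},
\end{equation}
where $\lambda$ runs over the cycle types, that is, the tuples of partitions of the $n_i$.

\medskip\noindent
\textbf{STEP 2.} Consider rational curves in the toric surface with contact orders $\lambda$ at given general points of the divisors of the $m_i$, and with one further free contact in the direction $-m(\n)$. Their number is $\deg h^\lambda$. Indeed, they are the maps $c\prod(x-x_b)^{k_bm_b}$. If $g$ is the divisibility of $m(\n)$, the product of the conditions confines $c$ to $g$ cosets of a one-parameter subgroup. Modulo rescaling of $x$, each coset gives $\deg h^\lambda/g$ curves.

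We use scattering diagrams with values in the Lie algebra
\[
[e_w,e_{w'}]=\langle w,w'\rangle e_{w+w'},
\]
truncated to $w\le\n$. Attach to the line $\theta_y(S_i)=0$ the element $\exp\sum_k(-1)^{k-1}e_{k[S_i]}/k^2$. Complete to a consistent diagram $\mathfrak D$ by adding rays, those of class $w$ pointing in the direction $m(w)$. By \cite{gps}, Theorem 2.8, the coefficient of $e_\n$ far in the direction $m(\n)$ is
\[
\sum_\lambda\frac{N^{trop}(\lambda)}{|\mathrm{Aut}\,\lambda|}\prod_{k\in\lambda}\frac{(-1)^{k-1}}{k^2}.
\]
By \cite{gps}, Theorem 3.4, $N^{trop}(\lambda)$ is the number of curves above, each weighted by $\prod_{k\in\lambda}k$. So this coefficient equals (\ref{length}).

\medskip\noindent
\textbf{STEP 3.} By \cite{br}, Theorems 1.1 and 1.3, the Jacobian algebra $B$ has a consistent scattering diagram in the same Lie algebra, with three properties. The coefficient of $e_w$ vanishes where no module of class $w$ is semistable. On the walls of the $S_i$ it carries the elements above. At a general stability condition, the coefficient of $e_\n$ is the Euler characteristic of the moduli space of stable modules.

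Restrict this diagram to the plane of the $\theta_y$. By Lemma \ref{incoming}, it agrees with $\mathfrak D$ at the end $-m(w)$ of every line. We claim that the two diagrams coincide. If they agree in all classes smaller than $w$, consistency shows that the difference of their coefficients of $e_w$ is constant along the line of $w$. It is therefore zero.

\medskip\noindent
\textbf{STEP 4.} Far in the direction $m(\n)$, the function $\theta_y$ approaches $\theta_0$ after rescaling. The walls near $\theta_0$ involve only classes with charge parallel to $m(\n)$, and these commute. By consistency, the coefficient of $e_\n$ is the same at all general points of $\n^\perp$ near $\theta_0$. At $\theta$ it is $e(M)$, by Theorem \ref{descr}. Hence $\cC$ has length $e(M)$.
\end{proof}

\end{document}
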